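\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\CH}{CH}
\newcommand{\Z}{\mathbf Z}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
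\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1.}}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1.}}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt}

\title{The Gersten conjecture with invertible finite coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $R$ be a noetherian regular semilocal ring and let $N\geq2$ be
invertible in $R$. We prove that the Gersten complex of $R$ for algebraic
$K$-theory with $\Z/N$-coefficients is exact at every term. We prove the
same for \'etale cohomology with finite locally constant coefficients of
invertible order. There is no condition on the dimension, the
ramification or the residue characteristics of $R$. For local rings,
exactness at the first term is a recent theorem of Feld. We also show
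that every regular semilocal ring is a filtered colimit of regular rings
of finite type over $\Z$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $R$ be a noetherian regular semilocal domain with fraction field $F$,
and let $X^{(c)}$ be the set of points of codimension $c$ in $X=\Spec R$.
Filtering $K$-theory by codimension of support gives a complex
\[
 0\to K_n(R)\to K_n(F)\to\bigoplus_{x\in X^{(1)}}K_{n-1}(\kappa(x))
 \to\bigoplus_{x\in X^{(2)}}K_{n-2}(\kappa(x))\to\cdots
\]
for each $n$. Gersten's conjecture, stated for local rings in
\cite[\S7]{Qui}, is that this complex is exact. It is true for local
rings containing a field. According to \cite{OAI3,OAI5}, it is false for
certain ramified local rings of mixed characteristic.

\head{Finite coefficients}
Write $K_n(-;\Z/N)$ for the homotopy groups of the cofibre of
multiplication by $N$ on the $K$-theory spectrum. The same filtration
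gives the complex
\begin{equation}\label{eq:K}
 0\to K_n(R;\Z/N)\to K_n(F;\Z/N)\to
 \bigoplus_{x\in X^{(1)}}K_{n-1}(\kappa(x);\Z/N)\to\cdots .
\end{equation}
Feld proved that its first map is injective when $R$ is local and $N$ is
invertible in $R$ \cite[Theorem~1.1]{Feld}. He also showed that this map
can have a kernel when $N$ is the residue characteristic
\cite[Theorem~1.1]{FeldC}. We prove exactness at all the terms when $N$
is invertible.

\subsection*{Main results}

\begin{theorem}\label{thm:K}
Let $R$ be a noetherian regular semilocal domain and let $N\geq2$ be
invertible in $R$. The complex \eqref{eq:K} is exact for every $n\in\Z$.
\end{theorem}

By the counterexamples just cited, neither the invertibility of $N$ nor
the use of finite coefficients can be dropped. We make no assertion about
rational coefficients.

\head{\'Etale cohomology}
The same proof gives the Bloch--Ogus theorem in this generality.

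\begin{theorem}\label{thm:H}
Let $R$ be a noetherian regular semilocal domain with fraction field $F$,
and let $\Lambda$ be a finite locally constant abelian sheaf on
$X=\Spec R$ whose order is invertible in $R$. For every $q$, the complex
\begin{equation}\label{eq:H}
 0\to H^q_{\et}(R,\Lambda)\to H^q_{\et}(F,\Lambda)\to
 \bigoplus_{x\in X^{(1)}}H^{q-1}_{\et}(\kappa(x),\Lambda(-1))\to\cdots
\end{equation}
is exact.
\end{theorem}

Exactness at the second term is purity: a class over $F$ that is
unramified in codimension one extends uniquely to $R$.

\begin{corollary}\label{cor:global}
Let $W$ be a noetherian regular scheme on which $N$ is invertible, and let
$\Lambda$ be a finite locally constant sheaf of $\Z/N$-modules on $W$.
The Gersten complexes on $W$ are flasque resolutions of the Zariski
sheaves $\mathcal K_n(\Z/N)$ and $\mathcal H^q(\Lambda)$ associated with
$K_n(-;\Z/N)$ and $H^q_{\et}(-,\Lambda)$. In particular,
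\[
 \CH^c(W)/N\simeq H^c_{\mathrm{Zar}}(W,\mathcal K_c(\Z/N)),
\]
and this group is zero if $c>0$ and $W$ is the spectrum of a semilocal
ring.
\end{corollary}

\head{Semilocal rings}
We remove all finiteness hypotheses on $R$ by means of the following
theorem. For local rings it is Popescu's answer to a question of Swan
\cite{Pop}. Our proof is different from his.

\begin{theorem}\label{thm:approx}
Every noetherian regular semilocal ring is a filtered colimit of regular
rings of finite type over $\Z$.
\end{theorem}

\subsection*{Relation with earlier results}

\head{Algebraic $K$-theory}
The equicharacteristic case is due to Quillen \cite{Qui} and Panin
\cite{Pan}. In mixed characteristic, \eqref{eq:K} was known to be exact
for discrete valuation rings \cite{Gil86}, for local rings essentially
smooth over them \cite{GL}, and for unramified regular local rings
\cite{Ska}. The closest results are two theorems of Feld. One is the
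injectivity theorem quoted above, which \cite[Appendix~A]{Feld} extends
to some semilocal rings with a single positive residue characteristic.
The other gives full exactness in dimension two, under a finiteness
hypothesis on normalizations \cite{FeldS}.

In low degrees there are integral results. Li proves injectivity and
purity for $K_2$ of every regular local ring \cite[Theorem~3.1]{Li}.
Chow groups of regular local rings are treated in
\cite[Theorem~1.2]{Laz}, and we claim no priority for the vanishing of
$\CH^c/N$ on local rings.

\head{\'Etale cohomology}
Exactness of \eqref{eq:H} goes back to \cite{BO,PZ} for smooth schemes
over a field. Versions over a discrete valuation ring or a Dedekind ring
are in \cite{Gei,Lud,GT}. Sakagaito proved exactness for henselian
regular local surfaces and Tate coefficients \cite{Sak}. Injectivity for
all regular local rings is \cite[Theorem~10.5]{Feld}.

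\head{Methods}
We take three ideas from \cite{Feld}: the description of classes by
finite Galois data, the use of destackification to parametrize torsors,
and the lowering of fibre dimensions by cutting a blowup with
hypersurfaces. The last is related to the residual intersections used to
smooth cycles in \cite{Hir,KV}. We use several auxiliary results of
\cite{Feld}, each stated where it is needed, but not its injectivity
theorems. Lemma~\ref{lem:snc} adapts Gillet's argument for discrete
valuation rings. The final limit argument is Panin's.

\subsection*{Strategy of the proof}

Fix a prime $\ell$ and suppose that $R$ is essentially of finite type over
$\Z[1/\ell]$. Let $\alpha$ be a cohomology class of the Gersten complex in
codimension $c>0$. We show that $\alpha=0$ by induction on $\dim R$.

\head{1. Passing to an alteration}
Up to a factor prime to $\ell$, the class $\alpha$ is the pushforward of a
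class on a regular alteration $Y$, supported on a normal crossings
divisor. The strata of this divisor have smaller dimension, so the class
is locally trivial on $Y$. It therefore comes from a Zariski cohomology
class $\beta\in H^c(Y,\cL)$ of a sheaf $\cL$ that admits arbitrary
pullbacks.

\head{2. Extending the class}
After a second alteration, $\beta$ is the pullback of a class
$\widetilde\beta$ on a smooth $X$-scheme $U$. We construct $U$ so that $Y$
meets its boundary divisor transversally. Both the ramification and the
gluing data of $\beta$ then extend from $Y$ to $U$. The class
$\widetilde\beta$ vanishes on the complement $U^\circ$ of this divisor.

\head{3. Moving the alteration}
We regard $Y$ as a relative zero-cycle on $U$ and link it to a cycle that
meets the boundary in smaller fibres. The complete intersections used for
linking deform into $U^\circ$, through families that stay proper inside
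$U$. After finitely many links, the pushforward of $\beta$ is seen to be
zero.

\head{4. Approximation}
A countable regular semilocal ring is a hypersurface in an unramified
one, because its cotangent complex has projective dimension at most one.
This gives Theorem~\ref{thm:approx}, and hence the general case.

\subsection*{Organization}

Sections~\ref{sec:conv} and~\ref{sec:lisse} set up the complexes and the
sheaf $\cL$. Section~\ref{sec:move} proves the moving lemma, and
Section~\ref{sec:extend} constructs $U$. The induction is carried out in
Section~\ref{sec:ft}. Section~\ref{sec:limit} treats arbitrary regular
semilocal rings.

\section{Conventions and elementary reductions}\label{sec:conv}

Regular rings and schemes are noetherian. By primary decomposition
\cite[Sublemma~2.3]{Feld}, it suffices to treat coefficients of
$\ell$-power order. We fix the prime $\ell$. Except in the proof of
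Theorem~\ref{thm:approx}, it is invertible on all schemes.

\begin{notation}[Coefficient theories]
A \emph{coefficient theory} is one of the graded functors
\[
 \textup{(K)}\quad T(W)=\bigoplus_nK_n(W;\Z/\ell^\nu),\qquad
 \textup{(H)}\quad T(W)=\bigoplus_{q,j}H^q_{\et}(W,\Lambda(j)),
\]
where $\Lambda$ is a finite locally constant sheaf of $\ell$-power order
on the base. For a field $F$ put $M(F)=T(\Spec F)$. This group is killed
by a power of $\ell$.

Let $W$ be regular of finite dimension. D\'evissage in case (K), and
absolute purity \cite[Expos\'e~XVI]{ILO} in case (H), identify the first
page of the coniveau spectral sequence with a complex
\[
 C^c(W)=\bigoplus_{w\in W^{(c)}}M(\kappa(w)).
\]
Its homogeneous components are the unaugmented Gersten complexes. We
write $A^c(W)$ for its cohomology, and $A^c(R)=A^c(\Spec R)$.
\end{notation}

\begin{sublemma}[Coniveau and localization]\label{sub:con}
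Let $W$ be a regular scheme of finite dimension.
\begin{enumerate}
\item If $A^c(W)=0$ for $c\geq2$, there is an exact sequence
$0\to A^1(W)\to T(W)\to A^0(W)\to0$.
\item For a regular divisor $V\subset W$ there is an exact sequence
\[
 \cdots\to A^{c-1}(V)\to A^c(W)\to A^c(W\setminus V)\to A^c(V)\to\cdots.
\]
\item Let $x_1,\dots,x_r$ be part of a regular system of parameters of a
regular local ring $R$. Suppose that $A^c(R/I)=0$ for all $c>0$ and all
ideals $I$ generated by a subset of the $x_i$. Then
$A^c(R[1/x_1\cdots x_r])=0$ for all $c>0$.
\end{enumerate}
\end{sublemma}

\begin{proof}
In (i), the spectral sequence has two columns on its second page. For
(ii), the chains supported on $V$ form a subcomplex $C^{\bullet-1}(V)$
with quotient $C^\bullet(W\setminus V)$. Assertion (iii) follows from (ii)
by induction on $r$.
\end{proof}

Thus Theorems~\ref{thm:K} and~\ref{thm:H} amount to the vanishing of
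$A^c(R)$ for all $c>0$ and all coefficient theories.

An \emph{$\ell'$-alteration} is a projective dominant morphism of integral
schemes that is generically finite of degree prime to $\ell$. We use the
following theorem of Gabber, in the form given by Temkin.

\begin{theorem}[{\cite[Expos\'e~X]{ILO}, \cite[Theorem~1.2.5]{Tem}}]
\label{thm:alt}
Let $Y$ be an integral scheme, projective over a ring essentially of
finite type over $\Z[1/\ell]$, and let $Z_1,\dots,Z_s\subsetneq Y$ be
closed. There are an $\ell'$-alteration $g:Y'\to Y$ with $Y'$ regular and
a strict normal crossings divisor $D\subset Y'$ such that every
$g^{-1}(Z_k)$ is a union of irreducible components of $D$.
\end{theorem}

To obtain this from the cited statement, blow up the $Z_k$, spread out to
a scheme of finite type over $\Z[1/\ell]$, and take the union of the
inverse images of the $Z_k$ as boundary.

\section{Gersten complexes and lisse classes}\label{sec:lisse}

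This section defines a sheaf $\cL$ whose cohomology can be paired with
algebraic cycles, and lifts Gersten classes along alterations. In
Sections~\ref{sec:lisse}--\ref{sec:ft}, $X$ is the spectrum of a regular
semilocal domain essentially of finite type over $\Z[1/\ell]$. We fix a
coefficient theory on $X$. In this section, schemes are separated and
essentially of finite type over $X$.

\subsection{Operations on Gersten complexes}

For a point $w\in W$ over $x\in X$, put
\[
 \delta(w)=\operatorname{trdeg}(\kappa(w)/\kappa(x))-\dim\cO_{X,x}.
\]
A \emph{$j$-cycle} is an integral combination of points with $\delta=j$.
Thus $X$ and its alterations have $\delta$-dimension zero. The niveau
spectral sequence of $K'$-theory modulo $\ell^\nu$, or of \'etale
Borel--Moore homology over $X$, gives a complex
\[
 C_j(W)=\bigoplus_{\delta(w)=j}M(\kappa(w))
\]
with differential $d$ and homology $A_j(W)$. If $W$ is regular and pure of
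$\delta$-dimension $e$, then $A^c(W)=A_{e-c}(W)$.

We use the following standard properties, with the usual normalization of
signs. They belong to Rost's formalism \cite[\S\S1--4]{Ros}. Rost works
over a field, but over our base they are supplied by the two spectral
sequences; see \cite[\S7]{Qui} and \cite[\S7]{Gil81} for case (K), and
\cite[\S3]{BO} and \cite{JSS} for case (H).
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item The groups $M(F)$ have restriction maps, norms, and multiplications
by $\{u\}$ that are additive in $u\in F^\times$. The projection formula
holds, and restriction followed by norm is the degree. A discrete
valuation $v$ has a residue $\partial_v$, with
$\partial_v(\{u\}m)=-\{\bar u\}\partial_vm$ when $v(u)=0$.
\item The component of $d$ from $w$ to $w'$ is
$\sum_vN_{\kappa(v)/\kappa(w')}\partial_v$, summed over the points $v$
above $w'$ in the normalization of $\overline{\{w\}}$.
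\item Proper pushforward, defined by norms, and smooth pullback, defined
by restrictions, are maps of complexes. So is restriction to a
localization.
\end{enumerate}

\begin{sublemma}[Homotopy invariance]\label{sub:hi}
For a vector bundle $N\to W$ of rank $m$, pullback is an isomorphism
$A_j(W)\to A_{j+m}(N)$.
\end{sublemma}

\begin{proof}
Filter both complexes by the $\delta$-dimension of the image in $W$. This
reduces us to $W=\Spec F$ and, by induction, to $m=1$. We have
$T(\mathbb A^1_F)=M(F)$. The map $M(F)\to M(F(t))$ is injective, with
retraction $a\mapsto\partial_t(\{t\}a)$. Now apply
Sublemma~\ref{sub:con}(i) to $\mathbb A^1_F$.
\end{proof}

For a function $t$ on $W$ with zero scheme $W_0$, define
$t^!:C_j(W)\to C_{j-1}(W_0)$ as follows: restrict to $W\setminus W_0$,
multiply by $\{t\}$, and take the components of $d$ that lie in $W_0$. By
(G1)--(G3), this is a map of complexes and commutes with proper
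pushforward. On algebraic cycles, $t^!$ denotes the usual operation. It
takes the divisor of $t$ on components not contained in $W_0$ and discards
the other components.

Both $t^!$ and $(t-1)^!$ are left inverse to the pullback from $X$ to
$\mathbb A^1_X$. Sublemma~\ref{sub:hi} therefore gives
\begin{equation}\label{eq:ends}
 t^!=(t-1)^!:A_{j+1}(\mathbb A^1_X)\longrightarrow A_j(X).
\end{equation}

\subsection{The sheaf of lisse classes}

In case (H), put $\Phi=T$. In case (K), let $\mathcal K$ be the
hypercomplete \'etale sheafification of connective $K$-theory modulo
$\ell^\nu$, and put
\[
 \Phi(W)=\bigoplus_{n\geq0}\pi_nR\Gamma_{\et}(W,\tau_{\leq2n}\mathcal K).
\]
The nonzero homotopy sheaves of $\mathcal K$ are $\Z/\ell^\nu(j)$ in
degrees $2j\geq0$, and its truncations commute with pullback
\cite[Sublemmas~4.4 and~8.3]{Feld}. For regular affine $W$ there is a
natural map $T(W)\to\Phi(W)$. It is bijective when $W$ is local
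\cite[Theorem~4.23]{Feld}. We need this only for fields and discrete
valuation rings.

In both cases, each homogeneous component of $\Phi$ has the form
$\pi_0R\Gamma_{\et}(-,\cF)$. Here $\cF$ is a sheaf of spectra with finitely
many nonzero homotopy sheaves, all finite locally constant of $\ell$-power
order. In particular, $\Phi$ commutes with filtered colimits of rings.

Let $O$ be a discrete valuation ring with fraction field $F$ and residue
field $k$. For $a\in\Phi(O)=T(O)$ and $u\in F^\times$, linearity of the
localization sequence gives
\begin{equation}\label{eq:dvr}
 \partial_v(a_F)=0,\qquad\partial_v(\{u\}a_F)=v(u)\,a_k.
\end{equation}

\begin{definition}[Lisse classes]
Let $\cL(W)$ be the group of families
$(a_w)\in\prod_{w\in W}M(\kappa(w))$ that are induced, Zariski locally on
$W$, by sections of $\Phi$. This is a Zariski sheaf, and it has pullbacks
along all morphisms. For $a\in\cL(W)$ and a $j$-cycle $\zeta=\sum n_w[w]$,
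put $a\cdot\zeta=(n_wa_w)_w\in C_j(W)$.
\end{definition}

\begin{lemma}[Lisse classes and cycles]\label{lem:lisse}
Let $a\in\cL(W)$.
\begin{enumerate}
\item If $W$ is regular and $a$ vanishes at its generic points, then
$a=0$.
\item We have $d(a\cdot\zeta)=0$. For $w\in W$ and $u\in\kappa(w)^\times$,
we have $d(\{u\}a_w)=a\cdot\operatorname{div}(u)$.
\item We have $t^!(a\cdot\zeta)=a|_{W_0}\cdot t^!\zeta$. For $g:W'\to W$
proper and a cycle $\zeta'$ on $W'$, we have
$g_*(g^*a\cdot\zeta')=a\cdot g_*\zeta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
A regular system of parameters at $w$ joins $w$ to a generic point by a
chain of discrete valuation rings. Applying \eqref{eq:dvr} along the chain
proves (i). For (ii), apply \eqref{eq:dvr} to the valuation rings in (G2)
and take norms. The first formula in (iii) follows from (ii), and the
second from (G1).
\end{proof}

\begin{construction}[The cap product]
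The complexes $C_\bullet$ of the open subsets of $W$ form a bounded
complex $\mathcal C_\bullet$ of flasque sheaves. For a $j$-cycle $\zeta$,
the rule $a\mapsto a\cdot\zeta$ is a map of complexes
$\cL\to\mathcal C_{j-\bullet}$. On hypercohomology it gives
\[
 H^c(W,\cL)\longrightarrow A_{j-c}(W),\qquad\beta\longmapsto\beta\cap\zeta.
\]
The formulas of Lemma~\ref{lem:lisse}(iii) are equalities of maps of
complexes of sheaves. Hence
\begin{equation}\label{eq:cap}
 t^!(\beta\cap\zeta)=\beta|_{W_0}\cap t^!\zeta,\qquad
 g_*(g^*\beta\cap\zeta')=\beta\cap g_*\zeta'.
\end{equation}
\end{construction}

\subsection{Lifting along an alteration}

\begin{proposition}[Lifting with supports]\label{prop:lift}
Let $f:Y\to X$ be an $\ell'$-alteration of degree $e$ with $Y$ regular.
Let $Z\subseteq X$ be closed of $\delta$-dimension at most $j$, and let
$\alpha\in A_j(Z)$. There is $\alpha'\in A_j(f^{-1}Z)$ with
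$f_*\alpha'=e\alpha$.
\end{proposition}

\begin{proof}
We follow the construction of pullbacks in \cite[\S\S11--12]{Ros}. Embed
$Y$ in $\mathbb P^m_X$. This is a regular immersion, with normal bundle
$N$ of rank $m$. The deformation to the normal bundle carries a function
$t$ with zero scheme $N$, and the complement of $N$ is
$\mathbb P^m_X\times\mathbb G_m$. Restrict this space to $Z$. Pull
$\alpha$ back to $\mathbb P^m_Z\times\mathbb G_m$, multiply by $\{t\}$,
and take the boundary in $A_{j+m}(N|_{f^{-1}Z})$. By
Sublemma~\ref{sub:hi}, the result is the pullback of a unique class
$\alpha'\in A_j(f^{-1}Z)$.

The group $A_j(Z)$ is a subgroup of $C_j(Z)$, and all our operations
commute with localization on $X$. To compute $f_*\alpha'$, we may
therefore assume that $X$ is local and that $Z=\{z\}$ is its closed point.
Then $\alpha\in M(\kappa(z))=\cL(Z)$ defines a lisse class on every
$\kappa(z)$-scheme.

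By Lemma~\ref{lem:lisse}(iii), the boundary above is $\alpha\cdot[C]$,
where $C$ is the normal cone of $f^{-1}(z)$ in $\mathbb P^m_z$. The cycle
$[C]$ is rationally equivalent to the pullback of the refined Gysin class
$f^![z]\in\CH_0(f^{-1}(z))$. Lemma~\ref{lem:lisse}(ii) now gives
$\alpha'=\alpha\cdot f^![z]$, so $f_*\alpha'=\deg(f^![z])\,\alpha$.

Finally, $[z]$ is obtained from $[X]$ by intersecting with the divisors of
a regular system of parameters. These intersections commute with $f^!$ and
$f_*$ \cite[Theorems~6.2 and~6.4, \S20.1]{Ful}. Since
$f_*f^![X]=f_*[Y]=e[X]$, we get $\deg(f^![z])=e$.
\end{proof}

\section{A moving lemma for relative zero-cycles}\label{sec:move}

A \emph{closed fibre} is a fibre over a closed point of $X$. The empty
scheme has Krull dimension $-1$. A scheme that is proper over $X$ and has
empty closed fibres is empty.

\begin{definition}[Admissible triples]
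An \emph{admissible triple} of relative dimension $r$ consists of a
projective $X$-scheme $Q$ and open subschemes
$U^\circ\subseteq U\subseteq Q$ such that $U$ is smooth over $X$ of
relative dimension $r$, and the closed fibres of $Q\setminus U^\circ$ have
dimension at most $r-1$.
\end{definition}

The scheme $Q$ may be singular outside $U$.

\begin{theorem}[Vanishing of the pushforward]\label{thm:move}
Let $(Q,U,U^\circ)$ be an admissible triple, and let
$\widetilde\beta\in H^c(U,\cL)$ restrict to zero on $U^\circ$. Let
$f:Y\to X$ be projective, where $Y$ is a local complete intersection
scheme, pure of $\delta$-dimension zero. For every $X$-morphism
$\varphi:Y\to U$,
\[
 f_*(\varphi^*\widetilde\beta\cap[Y])=0\quad\text{in }A^c(X).
\]
\end{theorem}

\begin{proof}
For any scheme $Y_1$ that is proper over $X$, pure of $\delta$-dimension
zero and equipped with an $X$-morphism to $U$, write $\langle Y_1\rangle$
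for the analogous class in $A^c(X)$. By \eqref{eq:cap}, it depends only on
the pushforward of the cycle $[Y_1]$ to $U$, and it is additive in this
cycle.

Put $\Delta=Q\setminus U^\circ$ and $Q_\infty=Q\setminus U$, with their
reduced structures. Let $h(Y)$ be the largest dimension of a closed fibre
of $\varphi^{-1}(\Delta)$. We argue by induction on $h(Y)$, for all
admissible triples at once. If $h(Y)=-1$, then $\varphi$ factors through
$U^\circ$ and $\langle Y\rangle=0$. Assume that $h(Y)\geq0$.

\step{The blowup}
Multiply the triple by a projective space containing $Y$, and pull back
$\widetilde\beta$. This does not change $h(Y)$ or $\langle Y\rangle$. We
may thus assume that $r\geq1$ and that $Y$ is a closed subscheme of $Q$
contained in $U$. Since $U$ is regular, the immersion is regular of
codimension $r$. Let $\mathcal I$ be its ideal.

Let $\pi:\widetilde Q\to Q$ be the blowup along $Y$. Its exceptional
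divisor $\widetilde Y$ is a $\mathbb P^{r-1}$-bundle over $Y$, and has
$\delta$-dimension $r-1$. The closed fibres of $\pi^{-1}(\Delta)$ have
dimension at most $r-1$ outside $\widetilde Y$, and at most $h(Y)+r-1$
inside it. We identify $Q_\infty$ with its inverse image in
$\widetilde Q$.

Choose an ample line bundle $\mathcal N$ on $Q$ such that
$\mathcal M=\pi^*\mathcal N(-\widetilde Y)$ is ample. For large $k$, every
section of $\mathcal M^k$ comes from a section of
$\mathcal I^k\mathcal N^k$ on $Q$. We write $\widetilde s$ for the section
of $\mathcal M^k$ defined by $s$.

\step{Two systems of sections}
For $i=1,\dots,r$ we choose an integer $k_i$ prime to $\ell$ and sections
\[
 s_i\in H^0(Q,\mathcal I^{k_i}\mathcal N^{k_i}),\qquad
 s_i'\in H^0(Q,\mathcal N^{k_i}),\qquad
 s_i'|_{Q_\infty}=s_i|_{Q_\infty}.
\]
Suppose that the first $i-1$ pairs have been chosen. Intersect
$V(\widetilde s_1,\dots,\widetilde s_{i-1})$ with each of the following:
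$\widetilde Q$, $\widetilde Y$, the closed fibres of $Q_\infty$, and the
closed fibres of $\pi^{-1}(\Delta)$. Let $\Xi\subset\widetilde Q$ be a
finite set of closed points that meets every irreducible component of each
intersection. Similarly, intersect $V(s_1',\dots,s_{i-1}')$ with $Q$ and
with the closed fibres of $\Delta$. Let $\Xi'\subset Q$ be a finite set of
closed points that meets every component of these intersections. Such sets
exist because $X$ is semilocal.

Take $k_i$ large and prime to $\ell$. By Serre vanishing, there is $s_i$
such that $\widetilde s_i$ is nonzero at every point of
$\Xi\cup(\Xi'\cap Q_\infty)$. By Serre vanishing again, there is $s_i'$
that agrees with $s_i$ on $Q_\infty$ and is nonzero at every point of
$\Xi'\setminus Q_\infty$. Thus each new section cuts every listed
component properly.

Put $Y'=V(\widetilde s_1,\dots,\widetilde s_r)$, $Z=V(s_1,\dots,s_r)$ and
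$Z'=V(s_1',\dots,s_r')$. After the $r$ cuts we have:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $Y'\cap Q_\infty=\varnothing$ and $Z'\cap\Delta=\varnothing$;
\item $Y'$ and $Z'$ have $\delta$-dimension at most $0$, and
$Y'\cap\widetilde Y$ has $\delta$-dimension at most $-1$;
\item $h(Y')\leq h(Y)-1$.
\end{enumerate}
Over $U$, the blowup is locally defined by $r-1$ equations in
$\mathbb P^{r-1}\times U$. Hence $Y'$ is locally defined by $2r-1$
equations in a regular scheme of $\delta$-dimension $2r-1$. By (b), it is
a local complete intersection, pure of $\delta$-dimension zero or empty.
By (c) and induction, $\langle Y'\rangle=0$. The set underlying $Z$ is
$Y\cup\pi(Y')$, so $Z$ is a complete intersection of codimension $r$
contained in $U$. The scheme $Z'$ is a complete intersection of
codimension $r$ contained in $U^\circ$, so $\langle Z'\rangle=0$.

\step{The link}
Put $k=k_1\cdots k_r$. We claim that
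\begin{equation}\label{eq:link}
 [Z]=k[Y]+\pi_*[Y'].
\end{equation}
By (b), no component of $Y'$ lies in $\widetilde Y$, and $\pi$ identifies
$Y'\setminus\widetilde Y$ with $Z\setminus Y$. It remains to compute the
multiplicity of $Z$ at a generic point $y$ of $Y$.

Put $O=\cO_{U,y}$ and $I=\mathcal I_y$. Then $\operatorname{gr}_I(O)$ is a
polynomial ring in $r$ variables over the artinian ring $O/I$. By (b),
$Y'$ misses the fibre of $\widetilde Y$ over $y$. The classes of the $s_i$
in degrees $k_i$ are therefore a homogeneous system of parameters of this
Cohen--Macaulay ring. So they form a regular sequence and generate the
initial ideal of $(s_1,\dots,s_r)$. It follows that $O/(s_1,\dots,s_r)$
has length $k\cdot\operatorname{length}(O/I)$. This proves
\eqref{eq:link}, and hence $\langle Z\rangle=k\langle Y\rangle$.

\step{The homotopy}
Let $\Gamma\subseteq Q\times\mathbb A^1$ be the common zero scheme of the
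sections $(1-t)s_i+ts_i'$. On $Q_\infty\times\mathbb A^1$ these sections
equal the $s_i$, which have no common zero there. Thus $\Gamma$ lies in
$U\times\mathbb A^1$, and $p:\Gamma\to\mathbb A^1_X$ is proper.

The fibres of $\Gamma$ at $t=0$ and $t=1$ are $Z$ and $Z'$. Along $Z$, the
$r$ equations together with $t$ form a regular sequence. Along $Z'$, the
same holds with $t-1$. Let $\zeta$ be the part of $\delta$-dimension one
of the fundamental cycle of $\Gamma$. Then $t^!\zeta=[Z]$ and
$(t-1)^!\zeta=[Z']$. Put $\gamma=p_*(\widetilde\beta|_\Gamma\cap\zeta)$.
By \eqref{eq:cap} and \eqref{eq:ends},
\[
 k\langle Y\rangle=\langle Z\rangle=t^!\gamma=(t-1)^!\gamma
 =\langle Z'\rangle=0.
\]
Since $k$ is prime to $\ell$, we conclude that $\langle Y\rangle=0$.
\end{proof}

\section{Extending a class to a smooth scheme}\label{sec:extend}

The aim of this section is Theorem~\ref{thm:extend}, which provides the
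input for Theorem~\ref{thm:move}. We fix one homogeneous component
$\pi_0R\Gamma_{\et}(-,\cF)$ of $\Phi$. In this section, $\Phi$ and $\cL$
refer to that component.

\subsection{Classes defined by finite groups}

Say that a connected scheme $B$ is \emph{effaceable} if the following
holds. For every finite \'etale $B$-scheme $B'$ and every finite locally
constant sheaf of $\ell$-power order on $B'$, each cohomology class of
positive degree dies on a finite \'etale cover of $B'$. We use two
results.
\begin{enumerate}[label=\textup{(E\arabic*)}]
\item The spectrum of a local ring is effaceable
\cite[Proposition~5.9]{Feld}. This rests on the norm-residue theorem and
\cite[Corollary~3.8]{Lud}.
\item Let $B$ be effaceable. A sheaf of spectra on $B_{\et}$ with finitely
many nonzero homotopy sheaves, all finite locally constant of $\ell$-power
order, is pulled back from a sheaf of the same kind on the finite \'etale
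site \cite[Proposition~5.12]{Feld}.
\end{enumerate}

\begin{sublemma}[Descent of the coefficients]
There are a connected scheme $B$, a morphism $X\to B$, and a sheaf of
spectra $\cA$ on the finite \'etale site of $B$ whose pullback is $\cF$.
The sheaf $\cA$ has finitely many nonzero homotopy sheaves, all finite of
$\ell$-power order.
\end{sublemma}

\begin{proof}
In case (H), take $B=X$ and a shifted Eilenberg--Mac Lane sheaf.

In case (K), let $B$ be the spectrum of the semilocalization of $\Z$ at
the positive characteristics of the closed points of $X$, or of
$\mathbf Q$ if there are none. By (E2), it suffices to show that $B$ is
effaceable. Classes of degree one are torsors and so are effaceable. For
higher degrees, trivialize the coefficients on a connected finite \'etale
cover and then adjoin $\mu_{\ell^\infty}$. We obtain a semilocal principal
ideal domain $O$. Its fraction field has $\ell$-cohomological dimension at
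most one \cite[II, \S3.3]{Ser}, and its closed residue fields have
$\ell$-cohomological dimension zero. By localization,
$H^q_{\et}(O,\mu_{\ell^k})=0$ for $q\geq3$, and the group in degree two is
generated by the classes of the closed points. These classes vanish
because $\operatorname{Pic}(O)=0$. Continuity completes the proof.
\end{proof}

Let a finite group $H$ act on a finite \'etale $B$-scheme $B_1$, and put
\[
 \Psi(H,B_1)=\pi_0\bigl(\cA(B_1)^{hH}\bigr).
\]
A \emph{marked $H$-torsor} over an $X$-scheme $W$ is an $H$-torsor
$\cT\to W$ with an equivariant $B$-morphism $\cT\to B_1$. It induces a
homomorphism
\[
 \Psi(H,B_1)\longrightarrow\pi_0\bigl(R\Gamma_{\et}(\cT,\cF)^{hH}\bigr)
 =\Phi(W).
\]
This is natural in $W$, in $B_1$, and under extension of the structure
group.

\begin{lemma}[Finite groups suffice locally]\label{lem:finite}
Let $W$ be the spectrum of a local ring over $X$, with a geometric point.
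Then $\varinjlim\Psi(H,B_1)\to\Phi(W)$ is bijective. The colimit runs over
pointed connected Galois covers $\cT\to W$ and $B_1\to B$ with a pointed
$B$-morphism $\cT\to B_1$, and $H$ is the Galois group of $\cT$.
\end{lemma}

\begin{proof}
The map is $\pi_0$ of a transformation between exact functors of $\cA$. We
show that this transformation is an equivalence. By the Postnikov
filtration, we may assume that $\cA$ is the Eilenberg--Mac Lane sheaf of a
finite $\pi_1(B)$-module. Let $G$ be the Galois group of $B_1$. Then
$\cA(B_1)^{hH}$ computes the continuous cohomology of $H\times_G\pi_1(B)$.
The inverse limit of these groups is $\pi_1(W)$, so the colimit computes
the cohomology of $\pi_1(W)$. By (E1), this is the \'etale cohomology of
$W$.
\end{proof}

\subsection{A smooth model for a tame torsor}

A \emph{relative normal crossings divisor} on a smooth $X$-scheme is a
finite family of divisors such that the intersection of any $m$ of them is
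smooth over $X$ and of codimension $m$, or empty.

\begin{lemma}[A versal pair]\label{lem:versal}
Let a finite $\ell$-group $H$ act on a nonempty finite \'etale $B$-scheme
$B_1$. There are a smooth projective $X$-scheme $V$ of constant relative
dimension, a relative normal crossings divisor $E=\bigcup_{j\in J}E_j$ on
$V$, and a marked $H$-torsor over $V\setminus E$ with the following
property. Every marked $H$-torsor over a field over $X$ is its pullback
along a point of $V\setminus E$.
\end{lemma}

\begin{proof}
This is the construction of \cite[\S6]{Feld}, with the boundary retained.
Let $\rho$ be the regular representation of $H$ over $X$, and put
$X_1=B_1\times_BX$. Let $H$ act on $\operatorname{End}(\rho)$ by right
multiplication, and put
\[
 \mathcal V=
 \bigl[\bigl(X_1\times_X\mathbb P(\cO\oplus\operatorname{End}(\rho))\bigr)/H\bigr],
 \qquad V_0=\bigl(X_1\times_X\operatorname{GL}(\rho)\bigr)/H.
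\]
The stack $\mathcal V$ is smooth and tame over $X$, with projective coarse
space, and it carries a tautological marked torsor. The scheme $V_0$ is a
dense open substack. Given a marked torsor over a field, choose a basis of
the twist of $\rho$ by this torsor. The basis and the marking define an
equivariant map from the torsor to $X_1\times\operatorname{GL}(\rho)$, and
hence a point of $V_0$ inducing it.

We apply destackification \cite[Theorem~B and Remark~1.3]{BR}. It gives a
sequence $\mathcal V'\to\mathcal V$ of blowups and root stacks with smooth
centres. The coarse space $V$ of $\mathcal V'$ is smooth and projective
over $X$, and the rigidification of $\mathcal V'$ is an iterated root stack
over $V$ along a relative normal crossings divisor $E$. The sequence is an
isomorphism over $V_0$, which remains dense and does not meet $E$
\cite[Lemma~6.7 and Sublemma~6.8]{Feld}. Thus $\mathcal V'$ has trivial
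generic stabilizers and is its own rigidification. So $\mathcal V'\to V$
is an isomorphism over $V\setminus E$. Pull back the tautological torsor
along $V\setminus E\to\mathcal V$.
\end{proof}

A morphism to $V$ need not be transversal to $E$. We correct this by a
logarithmic fibre product.

\begin{proposition}[A transversal model]\label{prop:model}
Let $Y$ be an integral projective $X$-scheme and let
$Z_1,\dots,Z_s\subsetneq Y$ be closed. Let $K'/\kappa(Y)$ be a finite
extension of degree prime to $\ell$, and let $\cT_0$ be a marked torsor
over $K'$ under a finite $\ell$-group. There exist:
\begin{enumerate}
\item an $\ell'$-alteration $g:Y'\to Y$ with $Y'$ regular and
$K'\subseteq\kappa(Y')$, and a strict normal crossings divisor
$D\subset Y'$ with irreducible components $(D_i)_{i\in I}$, such that each
$g^{-1}(Z_k)$ is a union of some of the $D_i$;
\item an admissible triple $(Q,U,U^\circ)$ in which $U\setminus U^\circ$
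is a relative normal crossings divisor with irreducible members
$(\cD_i)_{i\in I}$, and an $X$-morphism $\varphi:Y'\to U$ with
$\varphi^*\cD_i=D_i$;
\item a marked torsor $\cT$ over $U^\circ$ whose pullback to $\kappa(Y')$
is that of $\cT_0$.
\end{enumerate}
Moreover, we can arrange that $\bigcap_{i\in I'}\cD_i=\varnothing$
whenever $I'\subseteq I$ satisfies $\bigcap_{i\in I'}D_i=\varnothing$.
\end{proposition}

\begin{proof}
\step{The alteration}
Take $(V,E)$ as in Lemma~\ref{lem:versal}, and a $K'$-point of
$V\setminus E$ that induces $\cT_0$. Normalize $Y$ in $K'$, take the
closure of the graph of the rational map to $V$, and apply
Theorem~\ref{thm:alt}. We obtain (i), together with a morphism
$\psi:Y'\to V$ such that $\psi^*E_j=\sum_im_{ji}D_i$ for integers
$m_{ji}\geq0$.

\step{Coordinates for the boundary}
Write $\cO(D_i)$ as the pullback of $\cO(1,-1)$ along a morphism from $Y'$
to a product of two projective spaces over $X$. The canonical section of
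$\cO(D_i)$ lifts this morphism to the total space of $\cO(1,-1)$. Let
$P_i$ be the projective completion of this total space, and put
$P=\prod_iP_i$. The zero sections define a relative normal crossings
divisor $D^P=\bigcup_iD^P_i$ on $P$. We have a morphism $\chi:Y'\to P$
with $\chi^*D^P_i=D_i$.

\step{The fibre product}
On $V\times_XP$, let $e_j$ and $t_j$ be the canonical sections of
$\cO(E_j)$ and $\cO(\sum_im_{ji}D_i^P)$. Let $Q$ be the projective scheme
over $V\times_XP$ that parametrizes, for each $j\in J$, a line in the
direct sum of these two bundles containing the vector $(e_j,t_j)$. Let
$U\subseteq Q$ be the open subscheme on which every line projects
isomorphically to both summands. After trivializing the bundles, $U$ is
given in $V\times P\times\mathbb G_m^J$ by the equations
\[
 e_j=u_jt_j\qquad(j\in J).
\]
The morphism $U\to P$ is smooth, of the same relative dimension as $V/X$.
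Indeed, fix a point of $U$. If $t_j\neq0$ there, the $j$-th equation
eliminates $u_j$. For the other indices $j$, the point lies over $E_j$,
and the differential of the equation relative to $P$ is $de_j$. These
differentials are linearly independent.

Consequently $U$ is smooth over $X$, of the same relative dimension $r$ as
$V\times_XP$. The inverse images $\cD_i$ of the $D_i^P$ form a relative
normal crossings divisor on $U$. Its complement is
\[
 U^\circ=(V\setminus E)\times_X(P\setminus D^P),
\]
and this is the whole inverse image in $Q$ of the right-hand side. The
equalities of divisors $\psi^*E_j=\chi^*\sum_im_{ji}D^P_i$ lift
$(\psi,\chi)$ to $\varphi:Y'\to U$, with $\varphi^*\cD_i=D_i$. Pulling
back the torsor on $V\setminus E$ gives (iii).

\step{Admissibility}
Stratify $V\times_XP$ by the set $J'=\{j:e_j=t_j=0\}$. Over the stratum
$J'=\varnothing$, the scheme $Q$ maps isomorphically to its image, and the
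complement of $U^\circ$ has fibres over $X$ of dimension at most $r-1$. A
stratum with $J'\neq\varnothing$ lies in $(\bigcap_{j\in J'}E_j)\times_XD^P$,
so its fibres over $X$ have dimension at most $r-|J'|-1$. The fibres of
$Q$ over this stratum are products of $|J'|$ projective lines. Hence all
fibres of $Q\setminus U^\circ$ over $X$ have dimension at most $r-1$.

\step{Shrinking}
The regular divisor $\cD_i$ is the disjoint union of its irreducible
components, and exactly one of them meets $\varphi(Y')$. Remove the others
from $U$. Remove also each intersection $\bigcap_{i\in I'}\cD_i$ that
misses $\varphi(Y')$. These closed subsets are disjoint from $U^\circ$, so
the triple remains admissible.
\end{proof}

\subsection{Extension of Zariski classes}

\begin{theorem}[Extension after an alteration]\label{thm:extend}
Let $Y$ be a regular integral projective $X$-scheme, and let
$\beta\in H^c(Y,\cL)$ with $c\geq1$. There are an $\ell'$-alteration
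$g:Y'\to Y$ with $Y'$ regular, an admissible triple $(Q,U,U^\circ)$, an
$X$-morphism $\varphi:Y'\to U$, and a class
$\widetilde\beta\in H^c(U,\cL)$ such that
\[
 \varphi^*\widetilde\beta=g^*\beta,\qquad\widetilde\beta|_{U^\circ}=0.
\]
\end{theorem}

\begin{proof}
Put $K=\kappa(Y)$. By Lemma~\ref{lem:lisse}(i), $\cL_Y$ is a subsheaf of
the constant sheaf $M(K)$.

\step{Finite data}
By Lemma~\ref{lem:finite}, every germ of $\cL_Y$ is induced by a marked
torsor over an open subset. Cohomology on $Y$ commutes with filtered
colimits of sheaves. So $\beta$ comes from $H^c(Y,\cG)$, where
$\cG\subseteq\cL_Y$ is generated by finitely many sections
$b_k\in\cL(Y_k)$ on nonempty open subsets. We may assume that $b_k$ is
induced by an element $\psi_k\in\Psi(H_k,B_k)$ and a connected marked
$H_k$-torsor $\cT_k\to Y_k$, with $B_k$ a connected Galois cover of $B$.

Let $G_0\subseteq M(K)$ be the group generated by the $b_k$. Any
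topological space $S$ with open subsets $S_k$ carries the sheaf
\[
 \cG_S=\operatorname{im}\Bigl(\bigoplus_k\Z_{S_k}\longrightarrow
 \underline{G_0}\Bigr),
\]
where $\Z_{S_k}$ is extended by zero and its generator is sent to $b_k$.
This construction commutes with inverse images, and $\cG=\cG_Y$.

The space $Y$ is a cofiltered limit of finite $T_0$-spaces, and cohomology
commutes with this limit \cite[Tags~09XX and~0A37]{Sta}. Hence there are a
continuous map $\sigma:Y\to\Sigma$ to a finite $T_0$-space, open subsets
$\Sigma_k$ with inverse images $Y_k$, and a class
$\beta_\Sigma\in H^c(\Sigma,\cG_\Sigma)$ that induces $\beta$.

\step{One group for all relations}
The integral linear relations among the $b_k$ form a finitely generated
group. Apply Lemma~\ref{lem:finite} to $\Spec K$. We find a finite Galois
extension $L/K$ with group $H$, marked by some $B_1$ and dominating all
the $\cT_k$, such that the images of the $\psi_k$ in $\Psi(H,B_1)$ satisfy
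all these relations.

Let $H'\subseteq H$ be an $\ell$-Sylow subgroup and put $K'=L^{H'}$. Apply
Proposition~\ref{prop:model} to the marked $H'$-torsor
$\Spec L\to\Spec K'$ and to all proper closed subsets of $Y$ of the form
$\sigma^{-1}(C)$, with $C\subseteq\Sigma$ closed. We keep the notation of
that proposition.

\step{Extending the map to $\Sigma$}
For $y\in Y'$ put $I(y)=\{i:y\in D_i\}$, and for $u\in U$ put
$I(u)=\{i:u\in\cD_i\}$. The inverse image in $Y'$ of a closed subset of
$\Sigma$ is either $Y'$ or a union of some of the $D_i$. Since $\Sigma$ is
a $T_0$-space, $\sigma g(y)$ depends only on $I(y)$.

For $u\in U$, the intersection $\bigcap_{i\in I(u)}D_i$ is nonempty, and
any of its generic points $y$ satisfies $I(y)=I(u)$. Put
$\sigma_U(u)=\sigma g(y)$. If the inverse image of a closed set in $Y'$ is
$\bigcup_{i\in I'}D_i$, then its inverse image under $\sigma_U$ is
$\bigcup_{i\in I'}\cD_i$. Thus $\sigma_U:U\to\Sigma$ is continuous. It
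satisfies $\sigma_U\varphi=\sigma g$, and it is constant on $U^\circ$.
Put $U_k=\sigma_U^{-1}(\Sigma_k)$. This is the complement of those $\cD_i$
for which $g(D_i)$ misses $Y_k$.

\step{Extending the sections}
Consider the marked $H_k$-torsor $\cT\times^{H'}H_k$ over $U^\circ$. Its
pullback to $\kappa(Y')$ is that of $\cT_k$. We claim that it extends to
$U_k$.

Let $\cD_i$ meet $U_k$, let $y$ be the generic point of $D_i$, and put
$u=\varphi(y)$. Then $g(y)\in Y_k$, and $\cD_i$ is the only boundary
component through $u$. A local equation $z$ of $\cD_i$ pulls back to a
uniformizer at $y$. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the
maximal pro-$\ell$ extensions of both $\cO^{\mathrm{sh}}_{U,u}[1/z]$ and
$\cO^{\mathrm{sh}}_{Y',y}[1/z]$ are generated by the $\ell$-power roots of
$z$. So the map between the two pro-$\ell$ fundamental groups is an
isomorphism. Our torsor has monodromy in an $\ell$-group, and it is
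trivial over the second ring because $\cT_k$ is \'etale over $Y_k$. It is
therefore trivial over the first ring.

Since $\cD_i$ is irreducible, the torsor is unramified along $\cD_i$.
Purity of the branch locus \cite[Tag~0BMB]{Sta} extends it to $U_k$, and
the marking extends by normality. Let $\widetilde b_k\in\cL(U_k)$ be the
section induced by $\psi_k$ through this extension.

\step{The class}
On $U^\circ$, all the $\widetilde b_k$ are induced through the single
torsor $\cT$ by the images of the $\psi_k$ in $\Psi(H',B_1)$. They
therefore satisfy on $U^\circ$ every relation satisfied by the $b_k$. The
scheme $U$ is regular and $U^\circ$ is dense in it. By
Lemma~\ref{lem:lisse}(i), each relation holds wherever its terms are
defined. Hence $b_k\mapsto\widetilde b_k$ defines a map of sheaves
\[
 \sigma_U^{-1}\cG_\Sigma=\cG_U\longrightarrow\cL_U.
\]
Let $\widetilde\beta$ be the image of $\sigma_U^*\beta_\Sigma$. The
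sections $\varphi^*\widetilde b_k$ and $g^*b_k$ agree at the generic point
of $Y'$, and so they are equal. Thus $\varphi^*\widetilde\beta=g^*\beta$.
Finally, $\sigma_U$ is constant on $U^\circ$ and $c\geq1$, so
$\widetilde\beta|_{U^\circ}=0$.
\end{proof}

\section{Rings essentially of finite type}\label{sec:ft}

We now run the induction. Let $(\mathrm V_d)$ be the following statement:
for every regular semilocal domain $R$ of dimension at most $d$ that is
essentially of finite type over $\Z[1/\ell]$, and for every coefficient
theory on $R$, we have $A^c(R)=0$ for all $c>0$.

\begin{lemma}[Classes with normal crossings support]\label{lem:snc}
Assume $(\mathrm V_{d-1})$. Let $R$ be a regular local ring of dimension
at most $d$, essentially of finite type over $\Z[1/\ell]$, and let
$x_1,\dots,x_r$ be part of a regular system of parameters. For every
$c\geq1$, the map $A^c(R)\to A^c(R[1/x_1\cdots x_r])$ is injective.
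\end{lemma}

\begin{proof}
We invert one parameter at a time. Put $x=x_j$, $y=x_1\cdots x_{j-1}$,
$W=\Spec R[1/y]$ and $V=\Spec(R/x)[1/y]$. By Sublemma~\ref{sub:con}(ii),
it suffices to show that $A^{c-1}(V)\to A^c(W)$ is zero. By
$(\mathrm V_{d-1})$ and Sublemma~\ref{sub:con}(iii), the groups $A^i(V)$
vanish for $i>0$. This settles the case $c\geq2$. By
Sublemma~\ref{sub:con}(i), it also shows that every $b\in A^0(V)$ comes
from $\Phi(V)$.

\step{Lifting to an \'etale neighbourhood}
Let $\iota:W\to\Spec R$ be the inclusion. Absolute purity computes the
higher direct images of a locally constant sheaf across a normal crossings
divisor in terms of the branches of the divisor
\cite[XVI, Corollaire~3.1.4]{ILO}. Since $V(x)$ is transversal to $V(y)$,
the formation of $R\iota_*\cF$ therefore commutes with restriction to
$V(x)$. Let $R^h$ be the henselization of $R$ along $(x)$. Gabber's affine
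base change theorem \cite[Tag~09ZI]{Sta}, applied to $R\iota_*\cF$, gives
$\Phi(R^h[1/y])\simeq\Phi(V)$. By continuity, $b$ is induced by a class
$b'\in\Phi(R'[1/y])$, where $R'$ is an \'etale $R$-algebra with
$R'/x=R/x$. We may take $R'$ to be a domain.

\step{A bounding chain}
Let $\overline R$ be the normalization of $R$ in $\Frac R'$. It is finite
over $R$, hence semilocal, and $\Spec R'$ is open in $\Spec\overline R$ by
Zariski's main theorem. Let $\mathfrak b$ be an ideal defining the
complement. The copy of $\Spec R/x$ in $\Spec R'$ is closed in
$\Spec\overline R$. Its ideal $\mathfrak a$ is comaximal with
$\mathfrak b$ and is generated by $x$ on $\Spec R'$.

By the Chinese remainder theorem, choose $u\in\overline R$ that is
congruent to $x$ modulo $\mathfrak a^2$, and to $1$ modulo $\mathfrak b$
and modulo every maximal ideal not containing $\mathfrak a$. By Nakayama's
lemma, $u$ generates $\mathfrak a$.

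Consider the chain $\{u\}b'$ at the generic point of
$\Spec\overline R[1/y]$. By \eqref{eq:dvr}, its residue is $b$ at the
generic point of $V$, and zero at the other points of codimension one of
$\Spec R'[1/y]$. At the points of codimension one in $V(\mathfrak b)$ we
have $\bar u=1$, so the residue vanishes by (G1). Its boundary is
therefore $b$. Pushing forward to $W$ shows that $b$ has zero image in
$A^1(W)$.
\end{proof}

\begin{lemma}[Locally trivial classes are Zariski classes]\label{lem:zar}
Assume $(\mathrm V_{d-1})$. Let $Y$ be a regular integral scheme of finite
type over $X$ and of dimension at most $d$, and let $c\geq1$. If
$\alpha\in A^c(Y)$ vanishes in $A^c(\cO_{Y,y})$ for every $y\in Y$, then
$\alpha=\beta\cap[Y]$ for some $\beta\in H^c(Y,\cL)$.
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the cone of the map $\cL\to\mathcal C^\bullet$ to the
complex of Gersten sheaves. If $\dim\cO_{Y,y}<d$, the stalk of
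$\mathcal Q$ at $y$ is acyclic, by $(\mathrm V_{d-1})$,
Sublemma~\ref{sub:con}(i) and Lemma~\ref{lem:lisse}(i). So the cohomology
sheaves of $\mathcal Q$ have nonzero stalks only at closed points. Each of
their sections then has finite support, and they are direct sums of
skyscraper sheaves. For $c\geq1$ this gives
$H^c(Y,\mathcal Q)=\bigoplus_yA^c(\cO_{Y,y})$. The assertion follows from
the exact sequence $H^c(Y,\cL)\to A^c(Y)\to H^c(Y,\mathcal Q)$.
\end{proof}

\begin{theorem}[Exactness in finite type]\label{thm:ft}
The statement $(\mathrm V_d)$ holds for every $d\geq0$.
\end{theorem}

\begin{proof}
The case $d=0$ is clear. Assume $(\mathrm V_{d-1})$, let $X$ have
dimension $d$, and let $\alpha\in A^c(X)$ be homogeneous, with $c\geq1$.
Represent $\alpha$ by a class in $A_{-c}(Z)$, where $Z\subset X$ is closed
of codimension $c$. By Theorem~\ref{thm:alt}, there is an
$\ell'$-alteration $f:Y\to X$ with $Y$ regular such that $f^{-1}(Z)$ is a
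strict normal crossings divisor. The dimension formula gives
$\dim Y\leq d$.

By Proposition~\ref{prop:lift}, there is $\alpha'\in A^c(Y)$, supported on
$f^{-1}(Z)$, with $f_*\alpha'=\deg(f)\alpha$. By Lemma~\ref{lem:snc},
$\alpha'$ vanishes on every local ring of $Y$. Lemma~\ref{lem:zar} gives a
homogeneous class $\beta\in H^c(Y,\cL)$ with $\alpha'=\beta\cap[Y]$.

Apply Theorem~\ref{thm:extend} to $\beta$. The regular scheme $Y'$ is a
local complete intersection of $\delta$-dimension zero. By \eqref{eq:cap}
and Theorem~\ref{thm:move},
\[
 \deg(f)\deg(g)\,\alpha=(fg)_*(g^*\beta\cap[Y'])
 =(fg)_*(\varphi^*\widetilde\beta\cap[Y'])=0.
\]
Both degrees are prime to $\ell$, so $\alpha=0$.
\end{proof}

\section{Passage to arbitrary regular semilocal rings}\label{sec:limit}

We first prove Theorem~\ref{thm:approx}. We then transfer
Theorem~\ref{thm:ft} to the limit.

\subsection{Approximation}

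We write $L$ for the cotangent complex \cite{Ill} and use two standard
facts.
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item If $A$ is $\Z$ or any other regular ring, $A\to A'$ is a map to a
regular ring, and $\kappa$ is a field over $A'$, then
$H_i(L_{A'/A}\otimes^{\mathbf L}\kappa)=0$ for $i\geq2$. Indeed,
$L_{\kappa/A}$ and $L_{\kappa/A'}$ have homology only in degrees zero and
one. If the map is regular, the group also vanishes for $i=1$.
\item Over a noetherian ring $A$, a connective complex $C$ whose derived
fibres at all primes lie in degree zero is a flat module. Otherwise, take
a prime $\mathfrak p$ maximal such that
$H_i(C\otimes^{\mathbf L}A/\mathfrak p)\neq0$ for some $i>0$. By
maximality, every element outside $\mathfrak p$ acts injectively on this
group. So the group embeds in the homology of the fibre at $\mathfrak p$,
a contradiction.
\end{enumerate}

\begin{lemma}[A projective conormal module]\label{lem:conormal}
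Let $R$ be a countable regular semilocal domain of characteristic zero.
Write $R=P/I$, where $P$ is a polynomial ring over $\Z$ in countably many
variables. Then $I/I^2$ is a projective $R$-module, and
$\operatorname{Ext}^2_R(L_{R/\Z},R)=0$.
\end{lemma}

\begin{proof}
By (L1) and (L2), the complex $L_{R/P}[-1]$ is the flat module $I/I^2$.
Hence $L_{R/\Z}$ is represented by $[I/I^2\to\Omega_{P/\Z}\otimes R]$, and
the second assertion follows from the first.

Projectivity descends along faithfully flat maps \cite[Tag~05A9]{Sta}.
Since $R$ is semilocal, it suffices to check projectivity over the
completion $\widehat R$ of $R$ at each maximal ideal. By Cohen's theorem,
$\widehat R=S/(f)$ with $f\neq0$, where $S$ is a power series ring over a
Cohen ring or over a field of characteristic zero. The map $\Z\to S$ is
regular. A lift $P\to S$ induces a map $I/I^2\to(f)/(f^2)\simeq\widehat R$.
Together with the differential, it gives
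\[
 \theta:(I/I^2)\otimes_R\widehat R\longrightarrow
 (\Omega_{P/\Z}\otimes\widehat R)\oplus\widehat R.
\]
Let $\kappa$ be the residue field of a prime of $\widehat R$. The kernel
of the first component of $\theta\otimes\kappa$ is
$H_1(L_{R/\Z}\otimes^{\mathbf L}\kappa)$. On this kernel, the second
component is the composite
\[
 H_1(L_{R/\Z}\otimes^{\mathbf L}\kappa)\to
 H_1(L_{\widehat R/\Z}\otimes^{\mathbf L}\kappa)\to
 H_1(L_{\widehat R/S}\otimes^{\mathbf L}\kappa).
\]
Both arrows are injective, by (L1) for $R\to\widehat R$ and for $\Z\to S$.
So $\theta$ is injective on all fibres. By (L2), applied to its cone,
$\theta$ is injective with flat cokernel.

Its source is thus a pure submodule of a free module, and so is
Mittag--Leffler. Being also flat and countably generated, it is projective
\cite[Tag~059X]{Sta}.
\end{proof}

\begin{proposition}[A hypersurface presentation]\label{prop:hyper}
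Let $R$ be a countable regular semilocal domain of characteristic zero.
Then $R\simeq S/(t)$, where $S$ is a regular semilocal ring, $\Z\to S$ is
regular, and $t$ lies in $\fm\setminus\fm^2$ for every maximal ideal $\fm$
of $S$.
\end{proposition}

\begin{proof}
Keep the presentation $R=P/I$. Call a maximal ideal $\fm$ of $R$
\emph{ramified} if its residue characteristic $p$ is positive and
$p\in\fm^2$. For such an ideal, let $\mathfrak n\subset P$ be its inverse
image, and choose $i_\fm\in I$ with $p-i_\fm\in\mathfrak n^2$. Since $P/p$
is a polynomial ring over a field, $p\notin\mathfrak n^2$. Hence
$i_\fm\notin\mathfrak nI$. By Lemma~\ref{lem:conormal} and the Chinese
remainder theorem, there is a linear form $\lambda:I/I^2\to R$ with
$\lambda(i_\fm)\notin\fm$ for every ramified $\fm$.

The pushout of $P/I^2$ along $\lambda$ is a square-zero extension $S_2$ of
$R$ by a free module $Rt$. It is a flat deformation of $R$ over
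$\Z[t]/(t^2)$. The obstructions to extending it successively to flat
deformations $S_n$ over $\Z[t]/(t^n)$ lie in
$\operatorname{Ext}^2_R(L_{R/\Z},R)$ \cite[III, \S2.1]{Ill}, which is
zero. Put $S=\varprojlim S_n$.

The ring $S$ is $t$-adically complete, $t$ is a nonzerodivisor, and
$S/(t)=R$. Hence $S$ is noetherian, semilocal and regular, and $t$ is a
regular parameter at every maximal ideal. The local rings of $S$ are
domains of characteristic zero, so $S$ is flat over $\Z$.

Let $\fm_S$ be the maximal ideal of $S$ over $\fm$, and suppose that its
residue characteristic $p$ is positive. If $\fm$ is not ramified, then
$p\notin\fm_S^2$. If $\fm$ is ramified, then
$p\equiv\lambda(i_\fm)t\pmod{\fm_S^2}$, and again $p\notin\fm_S^2$. Thus
all fibres of $\Z\to S$ are regular. Prime fields are perfect, so the map
is regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
We may assume that $R$ is a domain. In positive characteristic, the map
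$\mathbf F_p\to R$ is regular. The assertion is then the N\'eron--Popescu
theorem, which says that a regular map of noetherian rings is a filtered
colimit of smooth maps \cite[Tag~07GC]{Sta}. Assume that $R$ has
characteristic zero. By \cite[Tag~07C3]{Sta}, it suffices to factor each
map $A\to R$, with $A$ of finite type over $\Z$, through a regular ring of
finite type over $\Z$.

\step{Reduction to countable rings}
Start with the image of $A$, and repeat the following enlargement
countably often. For each finite sequence $a_1,\dots,a_n$ in the current
subring, adjoin the entries of a finite generating set of its module of
linear relations over $R$. For each element of the subring that lies in
$(a_1,\dots,a_n)R$, adjoin the coefficients of one such expression.

The union is a countable subring $R'$. The map $R'\to R$ is flat by the
equational criterion, and every ideal of $R'$ is contracted from $R$. So
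the map is faithfully flat, and $R'$ is a regular semilocal domain. We may
replace $R$ by $R'$.

\step{The factorization}
Write $R=S/(t)$ as in Proposition~\ref{prop:hyper}. By N\'eron--Popescu,
$S$ is a filtered colimit of smooth $\Z$-algebras $S_i$, and we may assume
that $t$ comes from all of them. Then $A\to R$ factors through some
$S_i/(t)$. At the inverse image of each maximal ideal of $S$, the element
$t$ is a regular parameter of $S_i$. Hence $S_i/(t)$ is regular at the
inverse images of the maximal ideals of $R$. Its regular locus is open. By
prime avoidance, it therefore becomes regular after inverting an element
that maps to a unit of $R$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:K} and~\ref{thm:H}]
Let $R$ be a regular semilocal domain with fraction field $F$, and fix a
coefficient theory on $R$. We must show that $A^c(R)=0$ for $c>0$. We
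follow Panin's method \cite{Pan}.

Use Theorem~\ref{thm:approx}, and semilocalize each stage at the inverse
images of the maximal ideals of $R$. This writes $R=\varinjlim R_i$, where
the $R_i$ are regular semilocal domains essentially of finite type over
$\Z[1/\ell]$. If $R$ is local, the maps $R_i\to R$ are local. In case (H),
we may assume that $\Lambda$ is defined over all the $R_i$.

Let $\mathcal H$ be the Zariski sheaf associated with $T$. The functor $T$
commutes with filtered colimits of rings. By \cite[Tag~0A37]{Sta}, so does
$H^c(\Spec(-),\mathcal H)$. If the theorems hold for all local rings of a
regular scheme $W$, then the Gersten complex is a flasque resolution of
$\mathcal H$, and
\begin{equation}\label{eq:res}
 A^c(W)=H^c(W,\mathcal H).
\end{equation}

\step{Local rings}
We argue by induction on $\dim R$, the case of a field being clear. Choose
$x\in\fm_R\setminus\fm_R^2$. We may assume that $x$ comes from all the
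$R_i$, and it is then a regular parameter in each of them. By
Theorem~\ref{thm:ft} and Sublemma~\ref{sub:con}(iii),
$A^c(R_i[1/x])=0$ for $c>0$. The local rings of $R[1/x]$ have smaller
dimension than $R$. So \eqref{eq:res} applies to $R[1/x]$ as well as to
$R_i[1/x]$, and
\[
 A^c(R[1/x])=\varinjlim A^c(R_i[1/x])=0\qquad(c>0).
\]
Sublemma~\ref{sub:con}(ii) and the induction hypothesis for $R/x$ now give
$A^c(R)=0$ for $c\geq2$.

By Sublemma~\ref{sub:con}(i), the group $A^1(R)$ is the kernel of
$T(R)\to M(F)$. The map $T(R)\to T(R[1/x])$ is a colimit of maps that are
injective by Theorem~\ref{thm:ft}. The map $T(R[1/x])\to M(F)$ is
injective by Sublemma~\ref{sub:con}(i). Hence $A^1(R)=0$.

\step{Semilocal rings}
Formula \eqref{eq:res} now applies to $R$ and to the $R_i$. By
Theorem~\ref{thm:ft}, $A^c(R)=\varinjlim A^c(R_i)=0$ for $c>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
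The first assertion is the local case of the two theorems, applied to the
stalks. The resolution of $\mathcal K_c(\Z/N)$ ends with the divisor map
\[
 \bigoplus_{w\in W^{(c-1)}}\kappa(w)^\times/N\longrightarrow
 \bigoplus_{w\in W^{(c)}}\Z/N,
\]
whose cokernel is $\CH^c(W)/N$. The vanishing for semilocal rings follows
from Theorem~\ref{thm:K}.
\end{proof}

\section*{AI disclosure}

This manuscript was written by an AI system and has not been refereed.

\end{document}
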